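\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Cp}{\mathcal{C}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}[Pro]{Lemma}
\newtheorem{Thm}[Pro]{Theorem}
\newtheorem{Def}[Pro]{Definition}
\newtheorem{MThm}{Theorem}
\renewcommand{\theMThm}{\Alph{MThm}}

\begin{document}

\title{The compression of self-similar branch groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Hilbert compression exponents of the Gupta--Sidki groups and of
the Hanoi Towers group. They are $\log_4(3/2)$ and $\log_4(5/3)$, and the same
numbers are the $L_q$ exponents for $1<q\le 2$. These values come from general
upper and lower bounds, for a large class of contracting branch groups, in terms
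of distances and electrical resistances in Schreier graphs. The main technical
step is an estimate, valid for every isometric action on a uniformly convex Banach
space, on the displacement of elements supported deep in the tree.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about how well the classical groups of automorphisms of rooted trees
embed in Banach spaces. Let $G$ be a finitely generated group with word length
$|\cdot|$ and let $Y$ be a Banach space. The compression exponent $\alpha_Y(G)$
of Guentner and Kaminker \cite{GK} is the supremum of the $\alpha\ge0$ for which
some Lipschitz map $f:G\to Y$ satisfies
\[ \|f(g)-f(h)\|\ge |g^{-1}h|^{\alpha}\qquad\text{for all } g\neq h. \]
If only orbit maps of affine isometric actions on $Y$ are allowed, we get the
equivariant exponent $\alpha^{\#}_Y(G)\le\alpha_Y(G)$. For $Y=L_q$ we write
$\alpha_q$ and $\alpha_q^{\#}$. Thus $\alpha_2$ is the Hilbert compression exponent.

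Let $p$ be an odd prime and let $e=(e_1,\dots,e_{p-1})$ be a nonzero vector over
$\F_p$ whose entries have sum zero. The associated GGS group $G_e$, recalled in
section \ref{apps}, is an infinite $p$-group with two generators. The vector
$(1,-1,0,\dots,0)$ gives the Gupta--Sidki group \cite{GS}. We prove two main
applications.

\begin{MThm}\label{GGS}
Suppose that $e$ has $m$ nonzero entries. For $1<q\le2$,
\[ \alpha_q(G_e)=\alpha_q^{\#}(G_e)=\log_4\Bigl(1+\frac1m\Bigr). \]
In particular, every Gupta--Sidki group has Hilbert compression exponent
$\log_4(3/2)=0.2924\ldots$. For $q\ge2$,
\[ \alpha_q(G_e)\le\Bigl(1-\frac1q\Bigr)\log_2\bigl(1+m^{-1/(q-1)}\bigr), \]
and both $\alpha_q(G_e)$ and $\alpha_q^{\#}(G_e)$ equal the right hand side
whenever it is at most $1/q$.
\end{MThm}

\begin{MThm}\label{Hanoi}
Let $H$ be the Hanoi Towers group on three pegs. For $1<q\le2$,
\[ \alpha_q(H)=\alpha_q^{\#}(H)=\log_4(5/3)=0.3684\ldots. \]
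\end{MThm}

The square root of the metric of $L_1$ is Hilbertian, so $\alpha_1\le2\alpha_2$.
Hence none of these groups embeds quasi-isometrically in $L_1$. We do not
determine $\alpha_1$, nor $\alpha_q$ for large $q$.

All of these groups are amenable \cite{BKN}. The standard upper bound for the
Hilbert compression of an amenable group is $1/(2\beta)$, where $\beta\le1$ is
the speed exponent of the simple random walk (Austin, Naor and Peres \cite{ANP},
Naor and Peres \cite{NP1}). It can never be smaller than $1/2$. Amenable groups
with smaller exponent have been constructed by Austin \cite{Austin}, Olshanskii
and Osin \cite{OO}, Bartholdi and Erschler \cite{BE}, and Brieussel and Zheng
\cite{BZ}, in each case by choosing a sequence of parameters for the purpose.
Lower bounds in terms of growth and isoperimetry are due to Tessera
\cite{Tessera}. For the groups in theorems \ref{GGS} and \ref{Hanoi} we know of no
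earlier computation of the exponent, and of no earlier proof that it is below $1/2$.

Both theorems follow from a result about a class of groups that we call
\emph{admissible} (definition \ref{adm}). The class contains every finitely
generated, self-replicating, contracting, regular branch group that is torsion or
just infinite, and it also contains $H$. To such a group we attach three
exponential rates, read from its Schreier graphs (definition \ref{rates}). The
number $\lambda>1$ is the growth rate of distances, $R_q\ge1$ is the growth rate
of a $q$-resistance, and $Q_q$ is the decay rate of a $q$-capacity.

\begin{MThm}\label{Main}
Let $G$ be admissible and let $2\le q<\infty$.
\begin{enumerate}
\item For every $q$-uniformly convex Banach space $Y$,
\[ \alpha^{\#}_Y(G)\le\frac{\log R_q}{q\log\lambda}\le 1-\frac1q. \]
If $G$ is amenable, the same bounds hold for $\alpha_Y(G)$.
\item $\displaystyle \alpha_q^{\#}(G)\ge\frac1q\min\Bigl\{1,\frac{\log Q_q}{\log\lambda}\Bigr\}$.
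\end{enumerate}
\end{MThm}

In particular, an amenable admissible group has Hilbert compression exponent at
most $1/2$. We now outline the proof of the first part, which is the main point.

A branch group contains a copy of a finite index subgroup $K$ below each vertex
of level $n$, and these copies commute. Up to an arbitrarily small error, a
cocycle splits into one component for each copy. This is the mechanism of
Shalom's theorem on the reduced cohomology of products \cite{Shalom}, extended to
Banach spaces by Bader, Furman, Gelander and Monod \cite{BFGM}. The group permutes
the components, and the norms of the components of the generators form a weight
of bounded $\ell_q$ norm on the Schreier graph of level $n$. A word that represents
an element of one copy traces a loop in this graph. It follows that the
\emph{infimal} displacement of the copy is bounded by a resistance, which is far
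smaller than the length of the word.

An infimal displacement says nothing about a given orbit, since the infimum may
only be approached far away. We therefore pass to an ultraproduct, which shows
that for a fixed $n$ it is enough to move the base point a bounded distance. The
copy of $K$ is again a branch group, so the step can be repeated, and the
successive moves form a geometric series. The result is that an element supported
below a vertex of level $n$ has displacement at most about $R_q^{n/q}$, while its
length can be about $\lambda^n$.

Resistances in Schreier graphs were used to study random walks on groups of tree
automorphisms by Amir and Vir\'ag \cite{AV}, and capacities were used for
contracting groups by Matte Bon, Nekrashevych and Zheng \cite{MNZ}. Our two rates
$R_q$ and $Q_q$ are close relatives of the constants compared by Kigami
\cite{Kigami} in his study of energies on self-similar spaces.

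Section \ref{selfsim} reviews self-similar groups. Section \ref{graphs} defines
the three rates and relates them to word length. Section \ref{convex} collects
what we need about uniformly convex spaces. Section \ref{disp} contains the
displacement estimate, theorem \ref{deep}. We prove theorem \ref{Main} in section
\ref{proofC}, and theorems \ref{GGS} and \ref{Hanoi} in section \ref{apps}.

\section{Self-similar groups}\label{selfsim}
A general reference for this section is \cite{Nek}. Let $X$ be a finite alphabet
with at least two letters and let $X^*$ be the rooted tree of finite words. The
\emph{section} $g|_v$ of an automorphism $g$ at a vertex $v$ is defined by
$g(vw)=g(v)\,g|_v(w)$. We write $v*h$ for the automorphism that sends $vw$ to
$v\,h(w)$ and fixes all words that do not begin with $v$. Then
\begin{gather}
(gh)|_v=g|_{h(v)}\,h|_v,\qquad u*(v*h)=(uv)*h, \notag\\
g\,(v*h)\,g^{-1}=g(v)*\bigl(g|_v\,h\,(g|_v)^{-1}\bigr). \label{conj}
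\end{gather}

\begin{Def}\label{adm}
A group $G$ of automorphisms of $X^*$ is admissible if it has the following
properties.
\begin{enumerate}
\item (Contracting) There is a finite symmetric generating set $S\ni1$, closed
under taking sections, such that for each $g\in G$ we have $g|_v\in S$ for all
sufficiently long $v$.
\item (Self-replicating) For all $x,y\in X$ and $h\in G$ there is $g\in G$ with
$g(x)=y$ and $g|_x=h$.
\item (Regular branch) There is a nontrivial normal subgroup $K$ of finite index
with $x*K\subset K$ for all $x\in X$.
\item For each $k\in K$, the elements $v*k$ with $v\in X^*$ represent only
finitely many classes in $K/[K,K]$.
\end{enumerate}
\end{Def}

By induction, (2) and (3) hold with words of equal length in place of letters.
The group $K$ is finitely generated and infinite. It is not abelian, since an
element $k\in K$ that moves a vertex $v$ does not commute with $v*k$. If $G$ is
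torsion or just infinite, then $K/[K,K]$ is finite and (4) is automatic.

Until section \ref{apps} we fix an admissible group $G$, the set $S$, the subgroup
$K$, and a finite symmetric generating set $F$ of $K$. Word length is taken with
respect to $S$. We write $A\lesssim B$ if $A\le CB$ for a constant $C$ that depends
only on these data and on the convexity constants of section \ref{convex}.

Let $K_n$ be the direct product of the commuting subgroups $v*K$, $v\in X^n$. By
\eqref{conj} it is normal in $G$. It has finite index, and
$K=K_0\supset K_1\supset\cdots$.

Choose $n_0\ge1$ so that all sections at level $n_0$ of products of two elements of
$S$ lie in $S$. Then
\begin{equation}\label{contr}
\bigl|g|_v\bigr|\le|g|\ \text{ for all } v,\qquad
\bigl|g|_v\bigr|\le\tfrac12(|g|+1)\ \text{ if } |v|\ge n_0 .
\end{equation}

\begin{Lem}\label{bounded}
Let $p_0,p_1,\dots\in G$ with $|p_0|\le A$. Suppose that each $p_{i+1}$ is
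obtained by taking a section of $p_i$ at a nonempty word and multiplying it, on
either side, by an element of length at most $A$. Then $|p_i|$ is bounded by a
constant that depends only on $A$ and $n_0$.
\end{Lem}
\begin{proof}
The element $p_{i+n_0}$ is a product of a section of $p_i$ at a word of length at
least $n_0$ and of $n_0$ elements of length at most $A$. By \eqref{contr},
$|p_{i+n_0}|\le\frac12(|p_i|+1)+n_0A$. Also $|p_{i+1}|\le|p_i|+A$.
\end{proof}

\section{Schreier graphs and word length}\label{graphs}
The group $G$ acts on $X^n\times G$ by
\[ g\,(v,h)=(g(v),\,g|_v\,h). \]
The action is transitive because $G$ is self-replicating. Let $\Sigma_n$ be its
Schreier graph. A path in $\Sigma_n$ is a sequence of \emph{steps} $z\mapsto sz$
with $s\in S$, and the step from $(v,h)$ by $s$ has \emph{type} $(v,s)$. Right
multiplication of the second coordinate preserves steps and their types. We call
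the sets $X^n\times\{h\}$ \emph{tiles}.

A \emph{weight} is a function $\rho:X^n\times S\to[0,\infty)$. The $\rho$-length of
a path is the sum of the weights of the types of its steps, and $d_\rho(z,z')$ is
the infimum of the $\rho$-lengths of paths from $z$ to $z'$.

\begin{Def}\label{rates}
Fix $q\ge2$, and put
\begin{align*}
D_n&=\max_{u,v\in X^n,\ h\in S}\ \min\{|g| : g(u)=v,\ g|_u=h\},\\
\Res_n&=\sup_{\|\rho\|_q\le1}\ \min_{v\in X^n}\ \max_{k\in F}\
 d_\rho\bigl((v,1),(v,k)\bigr)^q,\\
\Cp_n&=\inf_\phi\ \sum_{s\in S}\ \sum_{z\in X^n\times G}|\phi(sz)-\phi(z)|^q .
\end{align*}
The infimum is over the real functions $\phi$ that equal $1$ on $X^n\times\{1\}$
and vanish outside $X^n\times S$. The rates are
\[ \lambda=\limsup_n D_n^{1/n},\qquad
R_q=\max\bigl\{1,\limsup_n\Res_n^{1/n}\bigr\},\qquad
Q_q=\liminf_n\Cp_n^{-1/n}. \]
\end{Def}

All of $D_n$, $\Res_n$ and $\Cp_n$ are finite and positive. We first show that
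$\lambda$ is also the growth rate of the lengths of the elements $v*k$. For
$k\in K$ put
\[ M_n(k)=\max_{v\in X^n}|v*k|,\qquad M_n=\max_{k\in F}M_n(k). \]

\begin{Pro}\label{rigid}
We have $\limsup_n M_n^{1/n}=\lambda$, and $1<\lambda<\infty$.
\end{Pro}
\begin{proof}
Write $\Lambda=\limsup M_n^{1/n}$. For $k\in F$ and $x\in X$, the element $x*k$
is a word of bounded length in $F$. So $M_{n+1}\lesssim M_n$ and $\Lambda<\infty$.
Take $k\in K$ with $|k|\ge2$. Since $(v*k)|_v=k$, \eqref{contr} gives
$|v*k|>2^i$ when $|v|=in_0$. So $\Lambda>1$.

\smallskip\noindent\emph{Proof that $\lambda\le\Lambda$.}
Let $U\supset S$ be a finite set that meets every coset of $K$. For $x,y\in X$ and
$\gamma\in U$, fix an element $g_{x,y,\gamma}$ that sends $x$ to $y$ with section
$\gamma$, and write it as an element of $U$ times an element of $K$. Let $F'$ be
the finite set of these elements of $K$.

We claim that for $u,v\in X^n$ and $h\in S$ there is $g$ with $g(u)=v$ and
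$g|_u=h$ of the form
\[ g=\gamma\,(u_0*k_0)(u_1*k_1)\cdots(u_{n-1}*k_{n-1}), \]
where $\gamma\in U$, $k_i\in F'$, and $u_i$ is the prefix of $u$ of length $i$. For
$n=0$ take $g=h$. If $\gamma k$ is such an element for $(u,v,h)$, then
$g_{x,y,\gamma}\,(x*k)$ is one for $(xu,yv,h)$. This proves the claim. Hence
$D_n\lesssim1+\sum_{i<n}M_i$, and $\lambda\le\Lambda$.

\smallskip\noindent\emph{Proof that $\Lambda\le\lambda$.}
Any $h\in G$ is the section at $v\in X^n$ of an element that fixes $v$ and has
length at most $|h|D_n$. By \eqref{conj},
\begin{equation}\label{conjcost}
M_n(hkh^{-1})\le M_n(k)+2|h|D_n .
\end{equation}
Moreover $M_n(\cdot)$ is subadditive, $M_n(k^{-1})=M_n(k)$, and
$M_{n+j}(k)=\max_{w\in X^j}M_n(w*k)$.

We use the classical double commutator identity, with $[a,b]=aba^{-1}b^{-1}$. Fix
a nontrivial commutator $k_0$ of two elements of $K$, and let $j$ be so large that
$k_0$ moves a vertex of level $j$. Given $w\in X^j$, some conjugate $g$ of $k_0$
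moves $w$. For $k_1,k_2\in K$, the element $g(w*k_1)^{-1}g^{-1}$ is supported below
$g(w)$, so it commutes with $w*K$. Therefore
\[ w*[k_1,k_2]=\bigl[[w*k_1,g],\,w*k_2\bigr], \]
which is a product of four conjugates of $k_0^{\pm1}$. By \eqref{conjcost},
\[ M_{n+j}([k_1,k_2])\le4M_n(k_0)+C(j,k_1,k_2)\,D_n . \]
Taking $[k_1,k_2]=k_0$ gives $\limsup M_n(k_0)^{1/n}\le\max\{4^{1/j},\lambda\}$.
Since $j$ is arbitrarily large and $\lambda\ge1$, this limit superior is at most
$\lambda$. The same bound follows for every commutator of elements of $K$, and then
for every element of $[K,K]$.

Finally let $k\in F$. By property (4) there is a finite set $T\ni k$ of
representatives for the classes of the elements $v*k$ in $K/[K,K]$. For $t\in T$
and $x\in X$ we can write $x*t=t'c$, with $t'\in T$ and with $c$ in a fixed finite
subset of $[K,K]$. So for every $\mu>\lambda$,
\[ \max_{t\in T}M_{n+1}(t)\le\max_{t\in T}M_n(t)+O(\mu^n). \]
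This gives $\Lambda\le\lambda$.
\end{proof}

Next we bound the length of an arbitrary element. Let $\sigma_n(g)$ be the number
of $v\in X^n$ with $g|_v\notin S$.

\begin{Lem}\label{length}
For each $\mu>\lambda$ there is $C$ such that
$|g|\le C\bigl(1+\sum_n\sigma_n(g)\mu^n\bigr)$ for all $g\in G$.
\end{Lem}
\begin{proof}
The set $T=\{v: g|_v\notin S\}$ is finite and closed under taking prefixes. We may
assume that it is nonempty. Let $U$ be a finite set of coset representatives for
$K_1$ in $G$. Put $c_\emptyset=g$, and for $v\in T$ write successively
\[ c_v=\gamma_v\prod_{x\in X}x*c_{vx},\qquad \gamma_v\in U,\ c_{vx}\in K. \]
For $v\ne\emptyset$ we have $c_v\in K$ and hence $\gamma_v\in K$. Unwinding the
recursion writes $g$ as a product of the elements $v*\gamma_v$ for $v\in T$ and the
elements $v*c_v$ for the children $v\notin T$ of vertices of $T$.

Taking sections in the recursion shows that $c_v=p_v\,g|_v$, where $p_\emptyset=1$
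and
\[ p_{vx}=(\gamma_v|_x)^{-1}\,p_v|_{y},\qquad y=g|_v(x). \]
By lemma \ref{bounded}, $|p_v|$ is bounded independently of $g$ and $v$. So $c_v$
lies in a fixed finite subset of $K$ whenever $v\notin T$. By proposition
\ref{rigid}, each factor attached to a vertex $v$ has length $O(\mu^{|v|})$.
\end{proof}

The last lemma of this section says that resistance grows no faster than it would
along a single path.

\begin{Lem}\label{Rbound}
$R_q\le\lambda^{q-1}$.
\end{Lem}
\begin{proof}
Fix $x\in X$ and $j\ge1$, and put $w=x^j$. Since $K$ has finite index, each $w*k$
with $k\in F$ is a word in $F$ of length at most $CM_j$, with $C$ independent of
$j$. Fix such words. Below, $C_j$ denotes constants that may depend on $j$.

Let $n=ij+i'$ with $0\le i'<j$, let $v=x^n$ and let $k\in F$. Then
$v*k=w^i*(x^{i'}*k)$. Write $x^{i'}*k$ as a word in $F$, substitute the fixed words
$i$ times, and then replace each letter of $F$ by a fixed word in $S$. This gives a
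word for $v*k$ of length $L\le C_j(CM_j)^i$, and so a path from $(v,1)$ to $(v,k)$.

Every terminal segment of this word represents an element of the form
\[ g=a_0\,(w*a_1)(w^2*a_2)\cdots(w^i*a_i),\qquad |a_l|\le C_j . \]
We have $g|_{w^i}=p_i$, where $p_0=a_0$ and $p_l=p_{l-1}|_w\,a_l$. By lemma
\ref{bounded}, $g|_v$ lies in a finite set $B$ that depends only on $j$. Thus the
path stays in $X^n\times B$. After we erase its loops, it has at most $|B|$ steps of
each type. H\"older's inequality now gives
\[ d_\rho\bigl((v,1),(v,k)\bigr)\le L^{1-1/q}\,|B|^{1/q}\,\|\rho\|_q . \]
Hence $R_q\le(CM_j)^{(q-1)/j}$. Let $j\to\infty$ and use proposition \ref{rigid}.
\end{proof}

\section{Uniformly convex spaces}\label{convex}
A Banach space $Y$ is \emph{$q$-uniformly convex} with constant $c>0$ if
\begin{equation}\label{uc}
\|\xi+\eta\|^q+\|\xi-\eta\|^q\ge2\|\xi\|^q+2c\|\eta\|^q\qquad(\xi,\eta\in Y).
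\end{equation}
For $1<r<\infty$ the space $L_r$ is $\max\{r,2\}$-uniformly convex \cite{BCL}.
Inequality \eqref{uc} passes to $\ell_q$-sums and to ultraproducts with the same
constant, and it implies that $Y$ is reflexive. From now on $q$ and $c$ are fixed
and every Banach space satisfies \eqref{uc}.

We recall the mean ergodic theorem. Let $N$ be a group of linear isometries of $Y$.
Then $Y$ is the direct sum of the space of invariant vectors and the closed span of
the vectors $\xi-g\xi$, $g\in N$. Indeed, the point of least norm in the closed
convex hull of $N\xi$ is invariant, which shows that the two subspaces span $Y$. A
nonzero invariant vector has an invariant norming functional by the
Ryll-Nardzewski theorem, which shows that the sum is direct.

We write $P_N$ for the projection onto the invariant vectors. It has the following
properties.
\begin{itemize}
\item It has norm at most $1$. On any finite set of vectors it is a limit of convex
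combinations of elements of $N$ (apply the above to a finite power of $Y$).
\item $gP_Ng^{-1}=P_{gNg^{-1}}$ for every linear isometry $g$. So if $N'$
normalizes $N$, then $P_N$ commutes with $N'$ and with $P_{N'}$.
\item If $N\subset N'$, then $P_{N'}P_N=P_NP_{N'}=P_{N'}$. If $N$ and $N'$ commute,
then $P_NP_{N'}=P_{NN'}$.
\end{itemize}

The next lemma is a form of Pisier's martingale inequality \cite{Pisier}.

\begin{Lem}\label{Bessel}
Let $E_1,\dots,E_l$ be commuting projections of norm at most $1$, and put
$P_i=(1-E_i)\prod_{j\ne i}E_j$. Then
$\sum_i\|P_i\xi\|^q\le2^{q-1}c^{-1}\|\xi\|^q$ for all $\xi\in Y$.
\end{Lem}
\begin{proof}
If $E$ is a projection of norm at most $1$, then
$\|E\xi\|\le\|\frac12(\xi+E\xi)\|$. So \eqref{uc}, applied to
$\frac12(\xi+E\xi)$ and $\frac12(\xi-E\xi)$, gives
\[ 2^{1-q}c\,\|\xi-E\xi\|^q\le\|\xi\|^q-\|E\xi\|^q . \]
Apply this to $E_i$ and the vector $E_{i-1}\cdots E_1\xi$, and sum over $i$. The
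right hand sides telescope, and $\|P_i\xi\|\le\|(1-E_i)E_{i-1}\cdots E_1\xi\|$.
\end{proof}

An affine isometric action has the form $g\xi=\pi(g)\xi+b(g)$, where $\pi$ is a
linear isometric representation and $b(gh)=b(g)+\pi(g)b(h)$. We call $b$ a cocycle.
For amenable groups, Lipschitz maps can be replaced by cocycles. This is Gromov's
averaging argument, in the form given by Naor and Peres \cite{NP2}.

\begin{Lem}\label{average}
Let $G$ be amenable and let $f:G\to Y$ be a Lipschitz map with
$\|f(g)-f(h)\|\ge|g^{-1}h|^\alpha$ for $g\ne h$. Then $G$ has a cocycle $b$, in a
space satisfying \eqref{uc}, with $\|b(g)\|\ge|g|^\alpha$ for $g\neq1$.
\end{Lem}
\begin{proof}
Fix a right invariant mean on $G$. For a bounded map $\zeta:G\to Y$, let
$\|\zeta\|^q$ be the mean of $\|\zeta(\cdot)\|^q$. Take the completion of the
quotient by the null space. The group acts on it by right translations, and
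$b(g)(h)=f(hg)-f(h)$ is the required cocycle.
\end{proof}

\section{The displacement of deep elements}\label{disp}
The aim of this section is the following estimate.

\begin{Thm}\label{deep}
Let $G$ act on $Y$ by affine isometries, let $\xi\in Y$ and let $\tau>R_q^{1/q}$.
There is $C$ such that
\[ \|(v*k)\xi-\xi\|\le C\tau^{|v|}\qquad\text{for all } v\in X^*,\ k\in F. \]
\end{Thm}

\subsection{Infimal displacement}
For a cocycle $b$ and a finite set $A\subset G$, put
\[ \delta(b,A)=\inf_{\xi\in Y}\ \max_{g\in A}\|b(g)+\pi(g)\xi-\xi\| . \]
This quantity is subadditive in $b$, and it does not change when $A$ is conjugated.
By self-replication and \eqref{conj}, $\delta(b,v*F)$ depends only on the level of
$v$.

Throughout this subsection, $b$ is a cocycle of $G$ with $\|b(s)\|\le1$ for all
$s\in S$. For a subgroup $N$ we abbreviate $P_{\pi(N)}$ to $P_N$. Since $K_n$ is
normal, $P_{K_n}$ commutes with $\pi(G)$, and so $b_n=(1-P_{K_n})b$ is a cocycle.

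\begin{Lem}\label{split}
For $v\in X^n$ we have $\delta(b_n,v*F)\lesssim\Res_n^{1/q}$.
\end{Lem}
\begin{proof}
For $u\in X^n$ put
\[ E_u=P_{u*K},\qquad P_u=(1-E_u)\prod_{u'\ne u}E_{u'} . \]
The projections $E_u$ commute and their product is $P_{K_n}$. By \eqref{conj},
$\pi(g)P_u=P_{g(u)}\pi(g)$. Define a weight by
\[ \rho(u,s)=\|P_{s(u)}b(s)\| . \]
Lemma \ref{Bessel} gives $\|\rho\|_q\lesssim1$. The cocycle identity gives
\[ P_{sg(u)}\,b(sg)=P_{sg(u)}\,b(s)+\pi(s)\,P_{g(u)}\,b(g). \]
By induction, $\|P_{g(u)}b(g)\|$ is at most the $\rho$-length of the path from
$(u,1)$ spelled by any word for $g$. By the definition of $\Res_n$, there are a
vertex $v\in X^n$ and elements $g_k$, $k\in F$, with
\begin{equation}\label{loops}
g_k(v)=v,\qquad g_k|_v=k,\qquad \|P_v\,b(g_k)\|\lesssim\Res_n^{1/q}.
\end{equation}
It is enough to prove the lemma for this $v$.

Let $N=\{g\in G: g(v)=v,\ g|_v=1\}$. This subgroup commutes with $v*K$, and it
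contains $u*K$ for every $u\ne v$ in $X^n$. Hence
\[ \Pi:=P_N(1-P_{K_n})=P_N(1-E_v)=P_NP_v , \]
and $\Pi$ commutes with $\pi(v*K)$. For $h\in N$ and $\kappa\in v*K$, the equality
$b(h\kappa)=b(\kappa h)$ reads
\begin{equation}\label{comm}
(\pi(\kappa)-1)\,b(h)=(\pi(h)-1)\,b(\kappa).
\end{equation}
Applying $P_N$ shows that $P_Nb(h)$ is invariant under $v*K$. So $\Pi b(h)=0$ for
all $h\in N$. Now $g_k=(v*k)h$ for some $h\in N$, and therefore
\[ P_N\,b_n(v*k)=\Pi b(v*k)=\Pi b(g_k)=P_NP_v\,b(g_k). \]
By \eqref{loops}, these vectors have norm $\lesssim\Res_n^{1/q}$.

Finally, let $\xi=\sum_i\theta_i\,b_n(h_i)$ be a convex combination with
$h_i\in N$. By \eqref{comm} for the cocycle $b_n$, every $\kappa\in v*K$ satisfies
\[ b_n(\kappa)+\pi(\kappa)\xi-\xi=\sum_i\theta_i\,\pi(h_i)\,b_n(\kappa). \]
We can choose the combination so that the right hand side is arbitrarily close to
$P_Nb_n(\kappa)$ for all $\kappa\in v*F$.
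\end{proof}

The remaining part of $b$ restricts to a homomorphism on $K_n$. We control it with
property (4).

\begin{Lem}\label{inf}
For $v\in X^n$ we have
$\delta(b,v*F)\lesssim(n+1)\max_{i\le n}(1+\Res_i)^{1/q}$.
\end{Lem}
\begin{proof}
By property (4), every homomorphism $\psi:K\to Y$ satisfies
\begin{equation}\label{hom}
\|\psi(w*k)\|\lesssim\max_{k'\in F}\|\psi(k')\|\qquad(w\in X^*,\ k\in F).
\end{equation}
Since $K_i\subset K_{i-1}$, we have the decomposition into cocycles
\[ b=P_K\,b+\sum_{i=1}^nP_{K_i}\,b_{i-1}+b_n . \]
Lemma \ref{split} handles the last term. The first term is a homomorphism on $K$,
so \eqref{hom} gives $\|P_Kb(v*k)\|\lesssim1$ for $k\in F$.

For $1\le i\le n$ write $v=uxw$, with $|u|=i-1$ and $x\in X$. The map
\[ \psi(k)=P_{K_i}\,b_{i-1}\bigl((ux)*k\bigr) \]
is a homomorphism on $K$, because $(ux)*K\subset K_i$. For the same reason it does
not change if a coboundary $\pi(\cdot)\xi-\xi$ is added to $b_{i-1}$. For $k\in F$,
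the element $(ux)*k=u*(x*k)$ is a product of boundedly many elements of $u*F$.
Hence, by lemma \ref{split},
\[ \|\psi(k)\|\lesssim\delta(b_{i-1},u*F)\lesssim\Res_{i-1}^{1/q}. \]
By \eqref{hom}, the same bound holds for $\psi(w*k)=P_{K_i}b_{i-1}(v*k)$. Summing
the $n+2$ terms proves the lemma.
\end{proof}

\subsection{Moving the base point a bounded distance}
We now turn lemma \ref{inf} into a statement that can be iterated. For an action of
$K$ and a finite set $A\subset K$, write
$\Delta(\xi,A)=\max_{g\in A}\|g\xi-\xi\|$.

\begin{Pro}\label{step}
Let $\tau>R_q^{1/q}$. There are $n\ge1$ and $C$ with the following property. For
every affine isometric action of $K$ on a space $Y$ satisfying \eqref{uc}, every
$\xi\in Y$ and every $v\in X^n$, there is $\xi'\in Y$ with
\[ \|\xi'-\xi\|\le C\,\Delta(\xi,F),\qquad
\Delta(\xi',v*F)\le\tau^n\,\Delta(\xi,F). \]
\end{Pro}
\begin{proof}
If $\Delta(\xi,F)=0$, take $\xi'=\xi$. Otherwise we may translate and rescale so
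that $\xi=0$ and $\Delta(0,F)=1$.

We first choose $n$. Let $T\ni1$ be a transversal for $G/K$. The maps $f:G\to Y$
with $f(gk)=k^{-1}f(g)$ for $k\in K$ form an affine space, which restriction to $T$
identifies with $\ell_q(T;Y)$. The group $G$ acts on it by the affine isometries
$(gf)(h)=f(g^{-1}h)$. Each $s\in S$ moves the origin by a distance $\lesssim1$.
Evaluation at $1$ is $1$-Lipschitz and $K$-equivariant. So lemma \ref{inf} gives,
for every $v\in X^n$,
\[ \inf_{\xi'\in Y}\Delta(\xi',v*F)\lesssim(n+1)\max_{i\le n}(1+\Res_i)^{1/q}. \]
The implied constant does not depend on $n$ or on the action. Since
$\tau>R_q^{1/q}\ge1$, we can fix $n$ such that
\begin{equation}\label{strict}
\inf_{\xi'\in Y}\Delta(\xi',v*F)<\tau^n
\end{equation}
for every action with $\Delta(0,F)=1$ and every $v\in X^n$.

Suppose that no $C$ works for this $n$. Then there are a vertex $v\in X^n$ and
actions on spaces $Y_i$, with $\Delta(0,F)=1$, such that $\Delta(\xi',v*F)>\tau^n$
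on the ball of radius $i$ in $Y_i$. Each element of $K$ moves the origin of $Y_i$ by
at most its length in $F$. So $K$ acts by affine isometries on the ultraproduct of
the $Y_i$ along a nonprincipal ultrafilter. The ultraproduct satisfies \eqref{uc}
and $\Delta(0,F)=1$. By \eqref{strict}, it contains a point, represented by a
bounded sequence $(\xi_i')$, with $\lim_i\Delta(\xi_i',v*F)<\tau^n$ along the
ultrafilter. This contradicts the choice of $Y_i$ for some large $i$.
\end{proof}

\begin{proof}[Proof of theorem \ref{deep}]
Take $n$ and $C$ from proposition \ref{step}, and put $\xi_0=\xi$ and
$\Delta_0=\Delta(\xi,F)$. Write $v=v_1\cdots v_lw$ with $|v_i|=n$ and $|w|<n$.
Apply the proposition for $i=1,\dots,l$ in turn, to the action in which $k\in K$
acts as $(v_1\cdots v_{i-1})*k$, to the point $\xi_{i-1}$ and to the vertex $v_i$.
We obtain points $\xi_i$ with
\[ \|\xi_i-\xi_{i-1}\|\le C\tau^{n(i-1)}\Delta_0,\qquad
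\Delta\bigl(\xi_i,(v_1\cdots v_i)*F\bigr)\le\tau^{ni}\Delta_0 . \]
Since $\tau>1$, the first bound sums to $\|\xi_l-\xi\|=O(\tau^{nl})$. For $k\in F$,
the length of $w*k$ in $F$ is bounded in terms of $n$. So the second bound shows
that $v*k$ moves $\xi_l$ by $O(\tau^{nl})$. The triangle inequality finishes the
proof.
\end{proof}

\section{Bounds on the compression}\label{proofC}

\begin{proof}[Proof of theorem \ref{Main}]
(1) Suppose that an affine isometric action satisfies
$\|g\xi-\xi\|\ge|g|^\alpha$ for $g\neq1$. Apply this to an element $v*k$ of length
$M_n$. Theorem \ref{deep} gives $M_n^\alpha\le C\tau^n$ for every
$\tau>R_q^{1/q}$. By proposition \ref{rigid}, $\lambda^\alpha\le R_q^{1/q}$. This is
the first inequality, and the second is lemma \ref{Rbound}. For amenable $G$, lemma
\ref{average} extends the bound to all Lipschitz maps.

(2) We may assume that $Q_q>1$. Let $0<\theta\le1$ satisfy $\lambda^\theta<Q_q$,
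and choose $\mu>\lambda$ with $\mu^\theta<Q_q$. Let $\phi_n$ be a function as in the
definition of $\Cp_n$, with energy at most $2\Cp_n$. Let $\pi_n$ be the permutation
representation of $G$ on $\ell_q(X^n\times G)$, and put
$\beta_n(g)=\pi_n(g)\phi_n-\phi_n$. Then $\|\beta_n(s)\|^q\le2\Cp_n$ for $s\in S$.
If $g|_v\notin S$, then $\phi_n(v,1)=1$ and $\phi_n(g(v,1))=0$. Hence
$\|\beta_n(g)\|^q\ge\sigma_n(g)$.

The $\ell_q$-sum
\[ b(g)=(\mathbf 1_{\{g\}}-\mathbf 1_{\{1\}})\oplus
\bigoplus_{n\ge0}\frac{\beta_n(g)}{\bigl((n+1)^2\,\Cp_n\bigr)^{1/q}}, \]
whose first term lies in $\ell_q(G)$, converges for $g\in S$. It therefore defines
a cocycle. There are constants $c',c''>0$ such that, for $g\ne1$,
\[ \|b(g)\|^q\ge c'\Bigl(1+\sum_n\sigma_n(g)\mu^{\theta n}\Bigr)
\ge c'\Bigl(1+\sum_n\sigma_n(g)\mu^{n}\Bigr)^{\theta}\ge c''|g|^\theta . \]
The middle inequality holds because $\theta\le1$ and the $\sigma_n(g)$ are integers.
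The last one is lemma \ref{length}. The representation permutes a countable set
$Z$, so $b$ is also a cocycle in $L_q(Z\times[0,1])$, which is isometric to $L_q$.
Rescaling $b$ gives $\alpha_q^{\#}(G)\ge\theta/q$.
\end{proof}

\section{Applications of theorem \ref{Main}}\label{apps}
Let $\Gamma_n$ be the simple graph on $X^n$ in which $u$ is joined to $s(u)$
whenever $s\in S$ and $s(u)\ne u$. In both of our examples there is, for each
$n\ge1$, a set of \emph{special} vertices in $X^n$ with the following property.
\begin{itemize}
\item[($\star$)] If $s\in S$ and $s|_u\ne1$, then $u$ is special and $s(u)=u$. Every
nontrivial element of $S$ occurs as such a section.
\end{itemize}
So each tile of $\Sigma_n$ is a copy of $\Gamma_n$, and different tiles are joined
only at special vertices. In both examples the sections of $S$ have bounded number
at each level, so the group is generated by a bounded automaton and is amenable by
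\cite{BKN}.

Let $q'=q/(q-1)$. The energy of a flow on $\Gamma_n$ is the sum over the edges of
the $q'$-th powers of its absolute values. The energy of a function is the sum over
the edges of the $q$-th powers of its absolute differences.

\begin{Lem}\label{flows}
Assume $(\star)$. Then $\diam\Gamma_n\le D_n\le2\diam\Gamma_n+1$. If any two special
vertices are joined by a unit flow of energy at most $A_n$, then
$\Res_n\lesssim1+A_n^{q-1}$.
\end{Lem}
\begin{proof}
Paths in $\Sigma_n$ project to $\Gamma_n$. Conversely, we can go from $(u,1)$ to
$(v,h)$, where $1\ne h\in S$, by walking to a suitable special vertex, taking one
step into the tile of $h$, and walking to $v$. This proves the first statement.

Let $\|\rho\|_q\le1$. Give each edge of $\Gamma_n$ the sum $\bar\rho$ of the weights
of the types that traverse it in either direction, so that
$\|\bar\rho\|_q\lesssim1$. Fix a special vertex $v$, and let $f$ be the
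$\bar\rho$-distance from $v$. Pair the differences of $f$ with a unit flow from $v$
to another special vertex $u$. H\"older's inequality gives
$f(u)\lesssim A_n^{1/q'}$. Walking to $u$, taking one step and walking back, we get
$d_\rho((v,1),(v,h))\lesssim1+A_n^{1/q'}$ for all $h\in S$. Concatenating such paths
gives the same bound for $k\in F$.
\end{proof}

In both proofs below we use two further facts about $1<q\le2$. The space $L_q$ is
$2$-uniformly convex, and $\alpha_q^{\#}\ge\alpha_2^{\#}$ for every finitely
generated group \cite{NP1}. So in this range it is enough to apply theorem
\ref{Main} with exponent $2$.

\subsection{GGS groups}
Let $X=\Z/p\Z$. The group $G_e$ is generated by the automorphisms $a$ and $t$ of
order $p$ given by
\[ a(xw)=(x+1)w,\qquad t(0w)=0\,t(w),\qquad t(iw)=i\,a^{e_i}(w)\quad(i\ne0). \]
Put $S=\langle a\rangle\cup\langle t\rangle$ and $I=\{i:e_i\ne0\}$, so that $|I|=m$.

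The sections at level one of a product of two elements of $S$ lie in $S$, so $G_e$ is
contracting. It is self-replicating, since $a$ is transitive on $X$ with trivial
sections and the sections of $t$ generate $G_e$. The vector $e$ is nonzero with sum
zero, so it is not constant. Hence $G_e$ is regular branch over the third term of
its lower central series \cite{FZ}. It is a torsion group because the entries of $e$
have sum zero \cite{Vov}. Thus $G_e$ is admissible.

\begin{proof}[Proof of theorem \ref{GGS}]
The special vertices of $\Gamma_n$ are $z_y=0^{n-1}y$, $y\in X$. The nontrivial
sections of elements of $S$ at level $n$ are $t^j|_{z_0}=t^j$ and
$t^j|_{z_i}=a^{je_i}$ for $i\in I$. So $(\star)$ holds.

The graph $\Gamma_1$ is complete. The graph $\Gamma_{n+1}$ consists of the $p$ copies
$\Gamma_ny$ of $\Gamma_n$ together with, for each $i\in I$, a complete graph on
$\{z_iy:y\in X\}$. We call these $m$ complete graphs the hubs. The special vertices
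of $\Gamma_{n+1}$ are the $z_0y$.

Any two copies are joined by an edge, so $\diam\Gamma_n\le2^n-1$. A path between two
special vertices of $\Gamma_{n+1}$ must cross the first copy to a hub, and must cross
the last copy from a hub. By induction it has length at least $2^{n+1}-1$. Lemma
\ref{flows} gives $\lambda=2$.

Fix $q\ge2$ and put $\kappa=1+m^{-1/(q-1)}=1+m^{1-q'}$.

\smallskip\noindent\emph{Flows.} We claim that for every $\theta\in\R^X$ with sum
zero there is a flow on $\Gamma_n$, with divergence $\theta_y$ at $z_y$ and zero
elsewhere, whose energy is at most $A_n\sum_y|\theta_y|^{q'}$, where
$A_n=O(\kappa^n)$. This is clear for $n=1$. On $\Gamma_{n+1}$, use in the copy
$\Gamma_ny$ the flow with divergence $\theta_y$ at $z_0y$ and $-\theta_y/m$ at each
$z_iy$, $i\in I$. Its energy is at most $A_n\kappa|\theta_y|^{q'}$. In each hub use
the flow with divergence $\theta_y/m$ at $z_iy$. Thus we may take
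$A_{n+1}=\kappa A_n+A_1$, which proves the claim. By lemma \ref{flows},
$R_q\le\kappa^{q-1}$.

\smallskip\noindent\emph{Functions.} We claim that for every $f\in\R^X$ and $r\in\R$
there is a function on $\Gamma_n$, with value $f_y$ at $z_y$, whose energy is at most
\[ B\,\kappa^{-(q-1)n}\sum_y|f_y-r|^q, \]
where $B$ depends only on $p$, $m$ and $q$. This is clear for $n=1$. For the inductive
step, choose $r_y$ to minimize $|f_y-r_y|^q+m|r-r_y|^q$. The minimum is
$\kappa^{-(q-1)}|f_y-r|^q$. In the copy $\Gamma_ny$ prescribe the value $f_y$ at
$z_0y$, the value $r$ at $z_iy$ for $i\in I$, and the value $r_y$ at the remaining
vertices $z_xy$. Apply the inductive hypothesis there with $r_y$ in place of $r$. The
function is constant on each hub, so the claim follows.

Now define $\phi$ on $\Sigma_n$ as follows. It is $1$ on the tile of $1$ and it is $0$
outside $X^n\times S$. On the tile of $t^j\ne1$ it is the function from the claim
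with value $1$ at $z_0$ and $0$ at the other special vertices. On the tile of
$a^j\ne1$ it is the function with value $0$ at $z_0$ and $1$ at the other special
vertices. Then
\[ \phi(z_0,h)=\mathbf 1_{\langle t\rangle}(h),\qquad
\phi(z_i,h)=\mathbf 1_{\langle a\rangle}(h)\quad(i\in I). \]
So $\phi$ does not change along steps between different tiles. Hence
$\Cp_n=O(\kappa^{-(q-1)n})$ and $Q_q\ge\kappa^{q-1}$.

Theorem \ref{Main} now gives
\[ \min\Bigl\{\frac1q,\Bigl(1-\frac1q\Bigr)\log_2\kappa\Bigr\}
\le\alpha_q^{\#}(G_e)\le\alpha_q(G_e)\le\Bigl(1-\frac1q\Bigr)\log_2\kappa . \]
For $q=2$ we have $\kappa=1+1/m\le2$, so both ends equal $\log_4(1+1/m)$.
\end{proof}

\subsection{The Hanoi Towers group}
Let $X=\{0,1,2\}$. The group $H$ is generated by the involutions $a_0,a_1,a_2$, where
\[ a_i(iw)=i\,a_i(w),\qquad a_i(xw)=yw\quad\text{if }\{i,x,y\}=X. \]
Put $S=\{1,a_0,a_1,a_2\}$. The sections at level one of a product of two elements of
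$S$ lie in $S$, so $H$ is contracting. Grigorchuk and \v{S}uni\'c \cite{GSu} showed
that $H$ is self-replicating and regular branch over $K=[H,H]$. Property (4) needs an
argument.

\begin{Lem}\label{Hadm}
The group $H$ is admissible.
\end{Lem}
\begin{proof}
The abelian group $K/[K,K]$ is finitely generated. So it is enough to show that every
homomorphism $\psi:K\to\R$ is bounded on $\{v*k:v\in X^*\}$ for each $k\in K$.

The quotient $H/K$ is an elementary abelian $2$-group. We may therefore assume that
$\psi(gkg^{-1})=\chi(g)\psi(k)$ for a character $\chi:H\to\{\pm1\}$. Since $K$ has
finite index, $\psi$ extends to a cocycle on $H$, that is,
$\psi(gh)=\psi(g)+\chi(g)\psi(h)$. If $\chi(a_i)=1$, then $\psi(a_i)=0$, because
$a_i^2=1$. There are three cases.

If $\chi(a_i)=-1$ for at most one $i$, then $\psi$ is a multiple of $\chi-1$, and it
vanishes on $K$.

Suppose that $\chi(a_i)=-1$ for all $i$. The element $g=a_2a_0a_1$ fixes the letter
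$0$ with trivial section, so it commutes with $0*K$. Since $\chi(g)=-1$, $\psi$
vanishes on $0*K$. By conjugation it vanishes on $K_1$, which has finite index, and
so it vanishes on $K$.

In the remaining case we may assume by symmetry that $\chi(a_0)=1$ and
$\chi(a_1)=\chi(a_2)=-1$. Put $\epsilon_0=-1$ and $\epsilon_1=\epsilon_2=1$. The
identity $\epsilon_{g(x)}\,\chi(g|_x)=\chi(g)\,\epsilon_x$ holds for the generators,
and hence for all $g\in H$. It implies that
\[ \psi'(g)=\sum_{x\in X}\epsilon_{g(x)}\,\psi(g|_x) \]
is again a cocycle for $\chi$. We have $\psi'(a_i)=\epsilon_i\psi(a_i)=\psi(a_i)$ for
each $i$, so $\psi'=\psi$. Thus $\psi(x*k)=\epsilon_x\psi(k)$, and
$|\psi(v*k)|=|\psi(k)|$ for all $v$.
\end{proof}

\begin{proof}[Proof of theorem \ref{Hanoi}]
The special vertices of $\Gamma_n$ are $z_i=i^n$. The only nontrivial sections of
elements of $S$ at level $n$ are $a_i|_{z_i}=a_i$, so $(\star)$ holds. The graph
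$\Gamma_1$ is a triangle. The graph $\Gamma_{n+1}$ consists of three copies
$\Gamma_ny$ and the three edges from $z_ix$ to $z_iy$, where $\{i,x,y\}=X$. Its
special vertices are the $z_ii$. As in the previous proof, $\diam\Gamma_n=2^n-1$, and
$\lambda=2$.

Take $q=2$ and regard $\Gamma_n$ as a network of unit resistors. By symmetry, as seen
from its special vertices it is equivalent to a star with three legs of the same
resistance $r_n$, and $r_1=1/3$. In $\Gamma_{n+1}$ the centres of the three stars
form a triangle with sides $2r_n+1$. The star--triangle transformation gives
\[ r_{n+1}=r_n+\tfrac13(2r_n+1),\qquad\text{so that}\qquad 2r_n+1=(5/3)^n . \]
Any two special vertices are joined by a unit flow of energy $2r_n$. By lemma
\ref{flows}, $R_2\le5/3$.

There is also a function of energy $2/(3r_n)$ that equals $1$ at $z_i$ and $0$ at the
other two special vertices. Let $\phi$ be this function on the tile of $a_i$, for
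each $i$. Let $\phi=1$ on the tile of $1$, and let $\phi=0$ elsewhere. Then
$\phi(z_i,h)=\mathbf 1_{\langle a_i\rangle}(h)$, so $\phi$ does not change along steps
between different tiles. Hence $Q_2\ge5/3$. By lemma \ref{Hadm} and theorem
\ref{Main}, both exponents equal $\log(5/3)/(2\log2)$.
\end{proof}

\end{document}
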